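\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\FF}{\mathbf F}
\newcommand{\GG}{\mathbf G}
\newcommand{\BB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\KK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tod}{\overset{d}{\longrightarrow}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Li}{Li}
\renewcommand{\Re}{\operatorname{Re}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title[The area law for zeros of random analytic functions]{The area law and Gaussian fluctuations for zeros of random analytic functions with general coefficients}
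\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the fluctuations of the complex zeros of $\GG_n(z)=\sum_k\xi_kf_{k,n}z^k$, where the $\xi_k$ are i.i.d.\ with an arbitrary non-degenerate law having a finite fourth moment. The weights $f_{k,n}$ belong to a class containing the Weyl, elliptic, flat and hyperbolic ensembles. The number of zeros in a domain is asymptotically normal, and its variance is of the order of the perimeter. Smooth linear statistics are asymptotically normal with variance tending to zero. Both variances are computed explicitly. They differ from the Gaussian ones by a fourth cumulant term, which disappears for generic domains and on all mesoscopic scales. The fourth moment condition is sharp. We also show that stable tails of different indices produce different local limits, as conjectured by Kabluchko and Zaporozhets.
\end{abstract}
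\maketitle

\section{Introduction}
\subsection{Statement of the problem}
A basic example of a random analytic function is
$$\FF(z)=\sum_{k=0}^\infty\xi_k\frac{z^k}{\sqrt{k!}},$$
with non-degenerate i.i.d.\ coefficients $\xi_k$. Write $\mu_G$ for the counting measure of the zeros of $G$, with multiplicities. Kabluchko and Zaporozhets \cite{KZ} proved that the zeros of $\FF$ have asymptotic density $1/\pi$ whenever $\E\log(1+|\xi_0|)<\infty$. They obtained similar laws of large numbers for a wide class of series $\sum_k\xi_kf_{k,n}z^k$.

A law of large numbers does not distinguish the zeros from a Poisson process. The fluctuations do. If the $\xi_k$ are standard complex Gaussian, then for a domain $\Omega$ with boundary length $|\Gamma|$ and a smooth, compactly supported $h$,
\begin{equation}\label{eq:gauss}
\Var\mu_\FF(r\Omega)\sim\frac{\zeta(3/2)}{8\pi^{3/2}}|\Gamma|\,r,\qquad
\Var\int h(z/r)\,\mu_\FF(dz)\sim\frac{\zeta(3)}{16\pi}\frac{\|\Delta h\|_{L^2}^2}{r^2},
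\end{equation}
and both statistics are asymptotically normal as $r\to\infty$. See Forrester and Honner \cite{FH}, Sodin and Tsirelson \cite{ST}, Shiffman and Zelditch \cite{SZ}, Nazarov and Sodin \cite{NS1,NS2}, and, for other Gaussian models, \cite{KN,Guo}. Growth of the variance like the size of the boundary is called the \emph{area law}, or class I hyperuniformity.

The proofs of \eqref{eq:gauss} rest on exact Gaussian formulas. For other laws the local correlations of the zeros are universal \cite{TV,NV}. This does not determine the variance, because each $\xi_k$ affects $\FF$ along a whole circle, so that distant zeros are dependent. The known bounds for the deviations of the number of zeros \cite{TV,NNS,BBS} have size $r^{1+o(1)}$, as for a Poisson process, while \eqref{eq:gauss} suggests $r^{1/2}$. Fluctuations with non-Gaussian coefficients have been studied for real zeros \cite{BCP,DNN,AN}, where the variance is comparable to the mean, and for Kac-type polynomials, whose zeros collapse onto a circle \cite{Ka}. To our knowledge, even the orders of magnitude in \eqref{eq:gauss} were unknown for $\xi_k=\pm1$.

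We prove the counterparts of \eqref{eq:gauss}, and the central limit theorems, for every law with a finite fourth moment. The law may be real or complex, may be discrete, and need not be centered. The result on smooth statistics is an analogue of the theorem of Cipolloni, Erd\H os and Schr\"oder \cite{CES} on fluctuations around the circular law.

Section~\ref{sec:results} states the results, first for $\FF$ and then in general, and Section~\ref{sec:special} deduces the special cases. The general proof has three steps. In Section~\ref{sec:reg} we smooth the logarithmic potential on a very small scale. In Section~\ref{sec:var} we compute its covariance and conclude that the smoothing scale can be made independent of $n$. In Section~\ref{sec:clt} we show that the law of $\xi_0$ can then be smoothed as well, and deduce normality. Section~\ref{sec:rest} contains the remaining proofs.

\subsection{Notation}
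We write $\D_r=\{|z|<r\}$, $\lambda$ for area measure, $\Li_a(x)=\sum_{m\ge1}m^{-a}x^m$, and $\|\theta\|$ for the distance from $\theta$ to $2\pi\Z$. Points of $\C\setminus\{0\}$ are written $z=e^{s+i\theta}$ and $z'=e^{s'+i\theta'}$. The $L^p$ norm of a random variable is $\|\cdot\|_p$. If $G\equiv0$, we put $\mu_G=0$.

A \emph{regular domain} $\Omega$ is a bounded open set whose boundary $\Gamma$ consists of finitely many disjoint piecewise $C^1$ Jordan curves, with $\Omega$ on one side of each. We orient $\Gamma$ positively and denote the outer normal by $\nu$. The mirror image of $\Omega$ in $\R$ has boundary $\Gamma^*$ and outer normal $\nu^*$. We call $\Gamma$ \emph{transversal} if no one-sided tangent at a point of $\Gamma\cap\R$ is horizontal.

If $\xi_0$ has finite variance, we put $\xi_k^\circ=\xi_k-\E\xi_k$ and normalize $\E|\xi_0^\circ|^2=1$, which does not change the zeros. The two relevant parameters are
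$$\tau=\E(\xi_0^\circ)^2,\qquad\kappa=\E|\xi_0^\circ|^4-2-|\tau|^2 .$$

\section{Statement of results}\label{sec:results}
\subsection{The flat model}
\begin{theorem}\label{th:flat}
Assume that $\E|\xi_0|^4<\infty$. Let $\Omega$ be a regular domain with transversal boundary $\Gamma\not\ni0$. There is a constant $V$ such that, as $r\to\infty$,
$$\frac{\Var\mu_\FF(r\Omega)}r\to V,\qquad\frac{\mu_\FF(r\Omega)-r^2\lambda(\Omega)/\pi}{\sqrt r}\tod N(0,V).$$
If $\Gamma$ meets $\Gamma^*$ and every circle centered at $0$ in sets of length zero, then
$$V=\frac{\zeta(3/2)}{8\pi^{3/2}}\,|\Gamma|,$$
whatever the law of $\xi_0$. If $\Omega=\D_1$, then $V=(\zeta(3/2)+\Li_{3/2}(|\tau|^2)+\kappa)/(4\sqrt\pi)$.
\end{theorem}
For example, the number of zeros of $\sum\pm z^k/\sqrt{k!}$ in $\D_r$ has variance asymptotic to $(\zeta(3/2)-1)r/(2\sqrt\pi)$. For coefficients uniform on the unit circle the constant is half as large.

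\subsection{The general result}
Consider
$$\GG_n(z)=\sum_{k=0}^\infty\xi_kf_{k,n}z^k,\qquad f_{k,n}\ge0,$$
where $n\to\infty$ need not be an integer. We assume that there are $T_0\in(0,\infty]$ and $u\in C^\infty(0,T_0)$ with $u''>0$ such that the following hold.
\begin{enumerate}
\item[(B1)] The sequence $k\mapsto\log f_{k,n}\in[-\infty,\infty)$ is concave.
\item[(B2)] For every compact interval $J\subset(0,T_0)$ we have $\log f_{k,n}=d_n-nu(k/n)+v_n(k/n)$ for $k/n\in J$, where $d_n\in\R$ and $(v_n)$ is bounded in every $C^j(J)$.
\end{enumerate}
These conditions hold for the elliptic, flat and hyperbolic weights
\begin{equation}\label{eq:examples}
\binom nk^{a},\qquad\Big(\frac{n^k}{k!}\Big)^{a},\qquad\binom{n+k-1}k^{a}\qquad(a>0).
\end{equation}
They also hold for the truncations of these weights to $k\le n$, which include the rescaled Weyl polynomials, and for the theta weights $e^{-k^2/n}$.

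The \emph{bulk} is the open annulus $\BB$ of those $z$ for which the equation $u'(t)=\log|z|$ has a solution $t=t(z)$. Let $R_0$ be its outer radius. In $\D_{R_0}$, the limiting measure $\mu$ of \cite{KZ} is carried by $\BB$ and has the density
$$\rho(z)=\frac1{2\pi|z|^2u''(t(z))},\qquad\text{that is,}\quad d\mu=\frac{dt\,d\theta}{2\pi}.$$
To a regular domain with $\Gamma\subset\BB$ we attach three weighted lengths:
$$P=\int_\Gamma\sqrt\rho\,|dz|,\qquad P^*=\int_{\Gamma\cap\Gamma^*}(\nu\cdot\nu^*)\sqrt\rho\,|dz|,\qquad P^\circ=\sum_{r>0}2\pi r\sqrt{\rho(r)}\,\beta_r^2 .$$
Here $\beta_r=\frac1{2\pi}\int_{\Gamma\cap\partial\D_r}d\theta$ is the signed fraction of the circle $\partial\D_r$ that lies on $\Gamma$.

\begin{theorem}\label{th:count}
Assume (B1), (B2) and $\E|\xi_0|^4<\infty$. Let $\Omega$ be a regular domain with transversal boundary $\Gamma\subset\BB$. Then $\E\mu_{\GG_n}(\Omega)=n\mu(\Omega)+O(n^\eps)$ for every $\eps>0$,
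$$\frac{\Var\mu_{\GG_n}(\Omega)}{\sqrt n}\to V(\Omega):=\frac{\zeta(3/2)P+\Li_{3/2}(|\tau|^2)P^*+\kappa P^\circ}{8\pi},$$
and $n^{-1/4}(\mu_{\GG_n}(\Omega)-n\mu(\Omega))\tod N(0,V(\Omega))$.
\end{theorem}

Let $(\Delta h)_{\rm rad}(z)$ denote the mean of $\Delta h$ over the circle $\partial\D_{|z|}$.

\begin{theorem}\label{th:smooth}
Assume (B1), (B2) and $\E|\xi_0|^4<\infty$. Let $h\in C^2_c(\D_{R_0})$ be real, with $\Delta h$ supported in $\BB$. Then $n\Var\int h\,d\mu_{\GG_n}$ converges to
$$V(h):=\frac1{16\pi^2}\int_\BB\Big(\zeta(3)\Delta h(z)^2+\Li_3(|\tau|^2)\Delta h(z)\Delta h(\bar z)+\kappa(\Delta h)_{\rm rad}(z)^2\Big)\frac{\lambda(dz)}{\rho(z)},$$
and $\sqrt n\,(\int h\,d\mu_{\GG_n}-\E\int h\,d\mu_{\GG_n})\tod N(0,V(h))$.
\end{theorem}

On all intermediate scales, away from the real axis, no trace of the law remains.

\begin{theorem}\label{th:meso}
Assume (B1), (B2) and $\E|\xi_0|^4<\infty$. Let $z_0\in\BB\setminus\R$, $r_n\to\infty$ and $r_n=o(\sqrt n)$. Let $\hat\mu_n$ be the image of $\mu_{\GG_n}$ under $z\mapsto\sqrt{\pi n\rho(z_0)}(z-z_0)/r_n$. For every regular domain $\Omega$ and every real nonzero $h\in C_c^2(\C)$, the statistics $\hat\mu_n(\Omega)$ and $\int h\,d\hat\mu_n$ are asymptotically normal. Their variances are asymptotic to the right-hand sides in \eqref{eq:gauss} with $r=r_n$.
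\end{theorem}

\subsection{Heavier tails}
The next theorem shows that the moment condition in Theorems~\ref{th:count} and~\ref{th:smooth} is sharp. In particular, for laws of finite variance, centered disks obey the area law if and only if $\E|\xi_0|^4<\infty$.

\begin{theorem}\label{th:converse}
Assume (B1), (B2), $\E|\xi_0|^2<\infty$ and $\E|\xi_0|^4=\infty$. The normalized variance in Theorem~\ref{th:count} tends to infinity if $P^\circ>0$. The normalized variance in Theorem~\ref{th:smooth} tends to infinity if $(\Delta h)_{\rm rad}\not\equiv0$.
\end{theorem}

For still heavier tails the local picture changes too. It was conjectured in \cite[Section 2.7]{KZ} that each stable index gives its own local universality class. For $\alpha\in(0,2]$ let $\mathcal Z_\alpha$ be a two-sided isotropic $\alpha$-stable L\'evy process with values in $\C$, and put
$$F_\alpha(w)=\int_\R e^{yw-y^2/2}\,d\mathcal Z_\alpha(y).$$
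Up to scaling, the zeros of $F_2$ are those of $\FF$ with complex Gaussian coefficients.

\begin{theorem}\label{th:stable}
Assume (B1) and (B2), and let $\P[|\xi_0|>x]$ be regularly varying with index $-\alpha\in(-2,0)$. Let $z_0\in\BB$ with $\arg z_0\notin\pi\mathbb Q$, and put $L_0=\sqrt{n/u''(t(z_0))}$. Then the zero process of $w\mapsto\GG_n(z_0e^{w/L_0})$ converges in distribution to $\mu_{F_\alpha}$. The laws of $\mu_{F_\alpha}$, $0<\alpha\le2$, are pairwise distinct.
\end{theorem}

\subsection{Open questions}
We do not treat boundaries that pass through the origin or the edge of the bulk. We expect that $2+\eps$ moments suffice in Theorem~\ref{th:count} for polygons and for disks not centered at $0$. It would also be interesting to find the fourth cumulant term for polynomials orthogonal with respect to a non-radial weight.

\section{Proofs: Special cases}\label{sec:special}
The weights \eqref{eq:examples} are log-concave in $k$ for $n\ge1$. They satisfy (B2) by Stirling's formula $\log x!=x\log x-x+\frac12\log x+\omega(x)$, in which $\omega^{(j)}(x)=O(x^{-j})$ for all $j\ge0$. Truncation to $k\le n$ replaces $T_0$ by $1$. For the theta weights $u(t)=t^2$ and $v_n=0$.

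\begin{proof}[Proof of Theorem~\ref{th:flat}]
Take $n=r^2$ and $\GG_n(z)=\FF(rz)$. Then $u(t)=\frac12(t\log t-t)$, $\BB=\C\setminus\{0\}$ and $\rho=1/\pi$. Apply Theorem~\ref{th:count}. In the first case $P=|\Gamma|/\sqrt\pi$ and $P^*=P^\circ=0$. For the unit disk $P=P^*=P^\circ=2\sqrt\pi$.
\end{proof}

\section{Smoothing the logarithmic potential}\label{sec:reg}
In this section only the variance of $\xi_0$ is assumed finite. Fix a compact centered annulus $K\subset\BB$ whose interior contains $\Gamma$, respectively the support of $\Delta h$. Fix $\eta\in(0,10^{-4}]$ and put
$$L=\sqrt n,\qquad W=L^\eta,\qquad K'=\{z\in K:\|2\theta\|\ge2W/L\}.$$
Thus $K'$ is $K$ without a thin neighborhood of $\R$. All estimates are for large $n$ and are uniform in the points involved. A quantity is \emph{negligible} if it is $O(n^{-A})$ for every $A$.

\subsection{The normalized weights}
Put $S(z)^2=\sum_kf_{k,n}^2|z|^{2k}$ and
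$$a_k=\frac{f_{k,n}z^k}{S(z)},\qquad b_k=|a_k|,\qquad x_k=\frac{k-nt(z)}L,\qquad X=\sum_k\xi_k^\circ a_k,\qquad\tilde X=\frac{\GG_n}S .$$
A prime on these symbols means evaluation at $z'$. Let $q(z,z')=|\sum_ka_k\overline{a_k'}|^2$.

The symbol $\partial$ stands for either of $L^{-1}\frac{\partial}{\partial s}$ and $L^{-1}\frac{\partial}{\partial\theta}$, and $\partial'$ for the same derivatives in $z'$. When differentiating within distance $O(1/L)$ of a point $z_1$, we first multiply all $a_k$ by $e^{-i\lfloor nt(z_1)\rfloor\theta}$. This does not change $|X|$, $|\tilde X|$ or $q$.

\begin{lemma}\label{lem:weights}
The following hold on $K$, for all fixed $j\ge0$ and $A>0$.
\begin{enumerate}
\item[(i)] $|\partial^ja_k|\le CL^{-1/2}e^{-A|x_k|}$, and, with $u''=u''(t(z))$,
$$b_k^2=L^{-1}\sqrt{u''/\pi}\,e^{-u''x_k^2}+O(L^{-2}e^{-|x_k|}).$$
If $b_k\ge n^{-A}$, then $b_{k+1}/b_k=1+O(L^{-1}\log n)$.
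\item[(ii)] Let $\Pi_k$ be a product of $m\ge1$ factors among $a_k,\overline{a_k},a'_k,\overline{a'_k}$ and their derivatives. Let $\omega$ be the sum of the corresponding angles $\pm\theta,\pm\theta'$. Then
$$\Big|\sum_k\Pi_k\Big|\le CL^{1-m/2}(1+L\|\omega\|)^{-A}.$$
If both points occur, the bound holds with an extra factor $e^{-cL|s-s'|}$.
\item[(iii)] For $|z-z'|\le A/L$, the difference $q(z,z')-e^{-\pi n\rho(z)|z-z'|^2}$ tends to $0$ together with its derivatives $\partial,\partial'$ of every order.
\item[(iv)] $\frac d{ds}\log S=nt(z)+O(1)$ and $\Delta\log S=O(n)$. For all $y\in\ell^2$,
\begin{equation}\label{eq:bessel}
n\int_K\Big|\sum_ky_ka_k\Big|^2d\lambda\le C\sum_k|y_k|^2 .
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $J$ in (B2) containing $t(K)$ in its interior. For $k/n\in J$, the numbers $f_{k,n}|z|^k$ are proportional to $\phi(x_k)$, where $t=t(z)$ and
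$$\log\phi(x)=-n\big(u(t+x/L)-u(t)-u'(t)x/L\big)+v_n(t+x/L)-v_n(t).$$
By Taylor's formula, $|\phi^{(j)}(x)|\le Ce^{-cx^2}$, $\phi(x)=e^{-u''x^2/2}+O(L^{-1}e^{-cx^2})$ and $(\log\phi)'(x)=O(1+|x|)$. By (B1), the terms with $k/n\notin J$ are $O(e^{-cL|x_k|})$ in the same normalization. Comparing sums with integrals gives (i) for $j=0$.

We have $\frac d{ds}b_k=(k-\bar k)b_k$, where $\bar k=\frac d{ds}\log S=\sum kb_k^2=nt+O(1)$. The higher derivatives of $\log S$ are multiples of the cumulants of the distribution $(b_k^2)$, and the $j$th cumulant is $O(L^j)$ for $j\ge2$. This gives the rest of (i) and the first two claims in (iv). The $a_k$ are orthogonal on $K$, and $n\int_Kb_k^2d\lambda\le C$ by (i). This proves \eqref{eq:bessel}.

Repeated summation by parts gives the first bound in (ii). If both points occur, then (i) gives $\sum|\Pi_k|\le CL^{1-m/2}e^{-cL|s-s'|}$, and we take the geometric mean of the two bounds. In (iii), $\sum a_k\overline{a_k'}$ is a Riemann sum for a Gaussian integral. The derivatives converge because those of every order are bounded, by (i).
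\end{proof}

\subsection{Characteristic functions and small balls}
Let $\psi(v)=\E e^{i\Re(v\xi_0^\circ)}$. For a discrete law $\psi$ does not decay. We use instead that the weights pass slowly through every polynomial scale.

\begin{lemma}\label{lem:char}
Fix $A$. Let $z,z'\in K'$ and $p,p'\in\C$ with $|p|,|p'|\le n^A$. Assume that $p'=0$, or that $\|\theta\pm\theta'\|\ge W/L$ for both signs. Then
$$\prod_k|\psi(pa_k+p'a_k')|\le C\exp\big(-c\min(|p|^2+|p'|^2,\sqrt L)\big).$$
The same holds if at most two factors are omitted.
\end{lemma}
\begin{proof}
We have $|\psi(v)|^2=\E\cos\Re(v(\xi_0-\xi_1))$. Restrict the expectation of $1-\cos$ to an event on which $\xi_0-\xi_1$ is bounded and nonzero. This gives $\eps_0>0$ and a unimodular $\omega$ with $|\psi(v)|\le e^{-c(\Re\omega v)^2}$ for $|v|\le2\eps_0$. We absorb $\omega$ into $p,p'$. Put $y_k=\Re(pa_k+p'a_k')$ and $m_k=\max(|p|b_k,|p'|b'_k)$. It suffices to bound from below the sum of $y_k^2$ over the indices with $m_k\le\eps_0$. Omitting two indices changes this sum by $O(1)$.

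The square $y_k^2$ equals $\frac12(|p|^2b_k^2+|p'|^2b_k'^2)$ plus terms oscillating with the frequencies $2\theta$, $2\theta'$ and $\theta\pm\theta'$. If all $m_k\le\eps_0$, then Lemma~\ref{lem:weights}(ii) gives $\sum y_k^2=(\frac12+o(1))(|p|^2+|p'|^2)$.

Otherwise let $k_*$ be the last index with $m_k>\eps_0$, say $|p|b_{k_*}>\eps_0$. Consider the next $M=\lfloor L/\sqrt W\rfloor$ indices. On this block $|p|b_k\ge\eps_0/2$, by Lemma~\ref{lem:weights}(i). The sequences $|p|b_k$ and $|p'|b_k'$ are unimodal and at most $\eps_0$ there. By Abel summation, the oscillating terms therefore sum to $O(L/W)=o(M)$. So the block contributes at least $cM\ge c\sqrt L$.
\end{proof}

\begin{lemma}\label{lem:ball}
(i) For fixed $A$, $z\in K'$ and $\eps\ge n^{-A}$, we have $\P[|X(z)|\le\eps]\le C\eps^2$.

(ii) There is $A_0\ge40$ such that $\P[|\tilde X(z)|\le n^{-A_0}]\le n^{-20}$ for all $z\in K$.
\end{lemma}
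\begin{proof}
Part (i) follows from Lemma~\ref{lem:char} and Esseen's inequality \cite{Es}, which bounds the probability by $C\eps^2\int_{|p|\le1/\eps}|\E e^{i\Re(pX)}|\lambda(dp)$.

For (ii) we use the lacunarity argument of \cite{TV}. Realize each $\xi_k$ as a fair choice between two independent copies. Call $k$ active if the distance between the copies lies in $[1/D,D]$, where $D\ge1$ is chosen so that this has probability $p_0>0$. Take $m=O(\log n)$ with $(1-p_0/2)^m\le n^{-20}$. By Lemma~\ref{lem:weights}(i) there are $k_1,\dots,k_m$ with $b_{k_{j+1}}\le b_{k_j}/(4D^2)$ and $b_{k_m}\ge n^{-C}$. Condition on everything except the choices at the active $k_j$. Different choices give values of $\tilde X$ at distance at least $b_{k_m}/(2D)$. For large $A_0$ at most one of them has modulus at most $n^{-A_0}$. Averaging gives the bound $(1-p_0/2)^m$.
\end{proof}

\subsection{The reduction}
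We treat the two statistics together:
\begin{align*}
&\text{(a)}&Z_n&=\mu_{\GG_n}(\Omega),&\la T,\varphi\ra&=\frac1{2\pi}(\Delta\varphi)(\Omega),&B&=L;\\
&\text{(b)}&Z_n&=n\int h\,d\mu_{\GG_n},&\la T,\varphi\ra&=\frac n{2\pi}\int\varphi\,\Delta h\,d\lambda,&B&=L^2.
\end{align*}
In case (a), $\la T,\varphi\ra$ depends only on $\varphi$ near $\Gamma$, and it equals $\frac1{2\pi}\int_\Gamma\nu\cdot\nabla\varphi\,|dz|$ if $\varphi$ is smooth there. In both cases $\la T,1\ra=0$ and
$$Z_n=\la T,\log S\ra+\la T,\log|\tilde X|\ra .$$

A \emph{cell} $Q$ is a disk of radius $1/L$ with center $z_Q\in L^{-1}\Z^2$. Take a partition of unity $(\chi_Q)$ subordinate to the cells, with $\partial^j\chi_Q=O(1)$, and put $T_Q=\chi_QT$. We keep only the $O(B)$ cells with $T_Q\ne0$. They satisfy
\begin{equation}\label{eq:C1}
|\la T_Q,\varphi\ra|\le C\sup_{2Q}(|\varphi|+|\partial\varphi|).
\end{equation}
Call $Q$ \emph{good} if $3Q\subset K'$. Let $T'$ be the sum of $T_Q$ over the good cells, and $T''=T-T'$. A centered annulus of width $1/L$ meets $O(L)$ cells. Hence the numbers $w_k=L^{-1}\sum_Qe^{-|x_k(z_Q)|}$ satisfy
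\begin{equation}\label{eq:w}
w_k\le C,\qquad\sum_kw_k\le CB,\qquad\sum_kw_k^2\le CB .
\end{equation}

Fix a smooth radial probability density $\vartheta$ supported in $\D_1$. Put $\vartheta_\delta=\delta^{-2}\vartheta(\cdot/\delta)$ and
$$g_\delta=\vartheta_\delta*\log|\cdot|,\qquad U_\delta=g_\delta(X),\qquad\delta_0=n^{-A_0}.$$
Then $g_\delta(x)=\int\log\max(|x|,|y|)\,\vartheta_\delta(y)\lambda(dy)$. So $g_\delta(x)=\log|x|$ for $|x|\ge\delta$, $g_\delta(x)=\log\max(|x|,\delta)+O(1)$, and $U_\delta+\log S$ is subharmonic.

We shall use the following \emph{radial independence}. Suppose that $|s-s'|\ge W/L$ and $\delta,\delta'\ge\delta_0$. Split the indices at $n(t(z)+t(z'))/2$. By Lemma~\ref{lem:weights}(i), $X(z)$ and $X(z')$ are sums over different halves, up to errors that are negligible in $L^2$. Since the derivatives of $g_\delta$ are polynomially bounded in $n$, $\Cov(U_\delta(z),U_{\delta'}(z'))$ is negligible. The same holds with $\tilde X$ in place of $X$. If $\E|\xi_0|^4<\infty$, the errors are negligible in $L^4$, and the conclusion extends to $\partial U_\delta(z)$ and $\partial'U_{\delta'}(z')$.

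\begin{lemma}\label{lem:cell}
For a good cell $Q$ and $\delta_0\le\delta'\le\delta\le1$,
$$\|\la T_Q,U_\delta\ra\|_4\le C,\qquad\|\la T_Q,U_\delta-U_{\delta'}\ra\|_2\le C\delta^{1/8}.$$
\end{lemma}
\begin{proof}
If $\varphi+\log S$ is subharmonic on $3Q$, then so is $\varphi+Cn|z-z_Q|^2$. The Riesz decomposition and Harnack's inequality then bound the total variation of $\Delta(\chi_Q\varphi)$ and the mean square of $\varphi$ on $Q$. This gives, for every cell,
\begin{equation}\label{eq:sub}
|\la T_Q,\varphi\ra|+\Big(n\int_Q\varphi^2d\lambda\Big)^{1/2}\le C\Big(1+\sup_{3Q}\varphi^++\varphi^-(z_Q)\Big).
\end{equation}
Let $\Lambda_Q=\sup_{3Q}(|X|+|\partial X|)$. By Sobolev's inequality and Lemma~\ref{lem:weights}(i), $\E\Lambda_Q^2\le C$. By Lemma~\ref{lem:ball}(i), all moments of $U_\delta(z)$ are bounded on $K'$. The first claim now follows from \eqref{eq:sub}.

In case (b) the second claim follows from H\"older's inequality and the bound $\P[U_\delta(z)\ne U_{\delta'}(z)]\le C\delta^2$. In case (a) the difference vanishes unless $|X|\le\delta$ somewhere on $\Gamma\cap Q$. If $\Lambda_Q\le\delta^{-1/2}$, this forces $|X|\le2\delta$ at one of $O(\delta^{-3/2})$ fixed points. Therefore
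\begin{equation}\label{eq:min}
\P\Big[\inf_{\Gamma\cap Q}|X|\le\delta\Big]\le C\delta^{1/2},
\end{equation}
and H\"older's inequality applies again.
\end{proof}

\begin{lemma}\label{lem:reduce}
The variable $Z_n-\la T,\log S\ra-\la T',U_{\delta_0}\ra$ has variance $o(B)$. In case (a) its $L^2$ norm is $O(W\log n)$.
\end{lemma}
\begin{proof}
We first show that $\|Z_n\|_4\le Cn^2$. Fix $r<r_1<r_2<R_0$. Let $M$ be the largest of the numbers $|\xi_k|f_{k,n}r_2^k$, attained at the index $N$. The maximum of $|\GG_n|$ is at most $CM$ on $\D_{r_1}$ and at least $M(r/r_2)^N$ on $\overline{\D_r}$. Jensen's inequality gives $\mu_{\GG_n}(\D_r)\le C(1+N)$. By (B1) and (B2), $f_{k+1,n}r_2\le e^{-c}f_{k,n}$ for $k\ge Cn$. So for $k\ge4Cn$ the event $\{N=k,M>0\}$ forces $|\xi_k|\ge e^{ck/2}\max_{k/4\le j\le k/2}|\xi_j|$. Its probability is exponentially small in $k$, which proves the claim.

Let $\mathcal G$ be the event that $\sup_{3Q}|\tilde X|\le n^{10}$ and $|\tilde X(z_Q)|>\delta_0$ for all cells. In case (a) we also require $|\tilde X|>\delta_0$ on $\Gamma\cap Q$ for all good cells. On $K'$ the deterministic function $\tilde X-X=\E\xi_0\sum a_k$ and its derivatives are negligible, by Lemma~\ref{lem:weights}(ii). So Lemma~\ref{lem:ball}(ii), \eqref{eq:min} and $\E\Lambda_Q^2\le C$ give $\P[\mathcal G^c]=O(n^{-19})$. The quantities $Z_n$, $\la T,\log S\ra$ and the smoothed statistics are all $O(n^2)$ in $L^4$. Their restrictions to $\mathcal G^c$ are therefore $o(1)$ in $L^2$. Also, $\la T',g_{\delta_0}(\tilde X)-U_{\delta_0}\ra$ is negligible in $L^2$.

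In case (a), on $\mathcal G$ we have $\la T',\log|\tilde X|\ra=\la T',g_{\delta_0}(\tilde X)\ra$. By transversality $T''$ involves $O(W)$ cells, and each contributes $O(\log n)$ by \eqref{eq:sub}. This settles case (a).

In case (b), \eqref{eq:sub} and the Cauchy--Schwarz inequality give, on $\mathcal G$,
$$|\la T,\log|\tilde X|-g_{\delta_0}(\tilde X)\ra|\le Cn\log n\cdot\lambda(\{z\in K:|\tilde X|\le\delta_0\})^{1/2}.$$
This is $o(1)$ in $L^2$ by Lemma~\ref{lem:ball}(ii). Finally, $\la T'',g_{\delta_0}(\tilde X)\ra$ is a sum of $O(WL)$ terms, each $O(\log n)$ in $L^2$. By radial independence, each has non-negligible covariance with only $O(W^2)$ others. The variance is $O(LW^3\log^2n)=o(B)$.
\end{proof}

\section{The variance and the mean}\label{sec:var}
In this section and the next, $\E|\xi_0|^4<\infty$.

\subsection{The covariance of the potential}
A circle meets about $L$ cells. We therefore need the covariance at two distant points of one circle up to $o(1/L)$. We obtain it from a fourth order expansion of the characteristic function. Expansions of this order were used for real zeros in \cite{BCP,DNN}.

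Let $\hat\vartheta(p)=\int e^{i\Re(py)}\vartheta(y)\lambda(dy)$. Comparing Laplacians shows that
\begin{equation}\label{eq:fourier}
g_\delta(x)=g_\delta(0)+\int(1-e^{i\Re(px)})\,\sigma_\delta(dp),\qquad\sigma_\delta(dp)=\frac{\hat\vartheta(\delta p)}{2\pi|p|^2}\lambda(dp).
\end{equation}
For $m\ge1$ define
$$c_m(\delta)=\frac1{m!}\int\Big(\frac{|p|^2}4\Big)^me^{-|p|^2/4}\sigma_\delta(dp).$$
Then $|c_m(\delta)|\le\frac1{2m}$, and $c_m(\delta)\to\frac1{2m}$ as $\delta\to0$. For fixed $\delta$, $c_m(\delta)$ decays faster than any power of $m$.

Let $\CC(z,z')=\Cov(U_\delta(z),U_{\delta'}(z'))$. A superscript $\gamma$ refers to centered Gaussian coefficients with variance $1$ and the same $\tau$. For a function of $(z,z')$ put
$$[F]=|F|+|\partial F|+|\partial'F|+|\partial\partial'F|.$$
Note that $[FG]\le C[F][G]$. Call $(z,z')$ \emph{resonant} if $|s-s'|<W/L$ and $\|j\theta+j'\theta'\|<W/L$ for some integers $1\le|j|,|j'|\le3$.

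\begin{proposition}\label{prop:two}
Let $z,z'\in K'$ and $\delta,\delta'\in[\delta_0,1]$, and put $\delta_1=L^{-1/200}$. Up to errors negligible in $[\cdot]$, the following hold uniformly.
\begin{enumerate}
\item[(i)] $\CC^\gamma=\sum_{m\ge1}c_m(\delta)c_m(\delta')\big(q(z,z')^m+|\tau|^{2m}q(z,\bar z')^m\big)$.
\item[(ii)] If $\delta,\delta'\ge\delta_1$, then $[\CC-\CC^\gamma]\le L^{-1/3}$.
\item[(iii)] If $(z,z')$ is not resonant, then
$$\Big[\CC-\CC^\gamma-\kappa\,c_1(\delta)c_1(\delta')\sum_kb_k^2b_k'^2\Big]\le o(L^{-1})\,e^{-cL|s-s'|}.$$
\end{enumerate}
\end{proposition}
\begin{proof}
By \eqref{eq:fourier}, $\CC=\iint\KK\,\sigma_\delta(dp)\sigma_{\delta'}(dp')$, where
$$\KK=\prod_k\psi(pa_k+p'a_k')-\prod_k\psi(pa_k)\prod_k\psi(p'a_k').$$
Since $\KK$ is the bilinear covariance of $e^{i\Re(pX)}$ and $e^{i\Re(p'X')}$, we have $[\KK]\le C|p||p'|$. As $\hat\vartheta$ decays rapidly, we may restrict the integral to $|p|,|p'|\le n^{A_0+1}$.

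Let $\ell=\log\psi$, which is $C^4$ near $0$, and let $H=L^{1/100}$. For $|p|,|p'|\le H$, and for all $p,p'$ in the Gaussian model, we have $\KK=e^{\Phi+\Phi'}(e^D-1)$, where
$$\Phi=\sum_k\ell(pa_k),\quad\Phi'=\sum_k\ell(p'a_k'),\quad D=\sum_k\big(\ell(pa_k+p'a_k')-\ell(pa_k)-\ell(p'a_k')\big).$$
The quadratic part of $\ell(v)$ is $\ell^\gamma(v)=-\frac14(|v|^2+\Re\tau v^2)$. The cubic part is purely imaginary. The coefficient of $|v|^4$ is $\kappa/64$.

To estimate remainders in $D$, let $f$ be a $C^2$ function with $f(0)=0$. Then $f(v+v')-f(v)-f(v')=\int_0^1\int_0^1\nabla^2f(xv+x'v')(v,v')\,dx\,dx'$, and the derivatives $\partial,\partial',\partial\partial'$ of this expression also involve only $\nabla^2f$. Hence, if $|\nabla^2f(v)|\le M$ for $|v|\le CL^{-1/2}(|p|+|p'|)$, Lemma~\ref{lem:weights}(i) gives
\begin{equation}\label{eq:rem}
\Big[\sum_k\big(f(pa_k+p'a_k')-f(pa_k)-f(p'a_k')\big)\Big]\le CM|p||p'|e^{-cL|s-s'|}.
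\end{equation}

(i) Suppose that $z,z'$ lie on the same side of $\R$. By Lemma~\ref{lem:weights}(ii), the sums $\sum a_k^2$, $\sum a_k'^2$ and $\sum a_ka_k'$ are negligible. So, up to a negligible multiple of $|p||p'|$,
$$\KK^\gamma=e^{-(|p|^2+|p'|^2)/4}\Big(\exp\Big(-\tfrac12\Re\Big(p\overline{p'}\sum_ka_k\overline{a_k'}\Big)\Big)-1\Big).$$
The mean of the last factor over $\arg p$ is $\sum_{m\ge1}(|p||p'|/4)^{2m}q(z,z')^m/m!^2$. This gives (i), since $q(z,\bar z')$ is negligible. For points on opposite sides, $\tau pp'\sum a_ka_k'$ takes the place of $p\overline{p'}\sum a_k\overline{a_k'}$.

(ii) Now $\delta,\delta'\ge H^{-1/2}$, so we may restrict the integral to $|p|,|p'|\le H$. There $E:=\Phi+\Phi'-\Phi^\gamma-\Phi'^\gamma$ satisfies $[E]\le CL^{-1/2}H^3$. By \eqref{eq:rem}, $[D-D^\gamma]\le CL^{-1/2}H|p||p'|$. Write
$$\KK=e^E\big(\KK^\gamma+e^{\Phi^\gamma+\Phi'^\gamma+D^\gamma}(e^{D-D^\gamma}-1)\big).$$
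The factor $e^{\Phi^\gamma+\Phi'^\gamma+D^\gamma}$ is a joint characteristic function, so its $[\cdot]$ is $O(H^2)$. Thus $[\KK-\KK^\gamma]\le CL^{-1/2}H^3|p||p'|$. Integration gives $CL^{-1/2}H^5\le L^{-1/3}$.

(iii) By radial independence we may assume that $|s-s'|<W/L$. Then $\|j\theta+j'\theta'\|\ge W/L$ for all $1\le|j|,|j'|\le3$.

If $\max(|p|,|p'|)>H$, then $[\KK]$ is negligible by Lemma~\ref{lem:char}, because each differentiation removes at most one factor from a product and costs a power of $n$. Combined with $[\KK]\le C|p||p'|$, this bounds $[\KK]$ by a negligible multiple of $|pp'|^{1/2}$. So this region contributes a negligible amount.

Let $|p|,|p'|\le H$, and insert in $D$ the Taylor polynomial of $\ell$ of degree four. We obtain monomials that involve both points and have frequencies $j\theta+j'\theta'$ with $|j|,|j'|\le3$. If one of $j,j'$ vanishes, the other has modulus at most $2$. By Lemma~\ref{lem:weights}(ii) and the definition of $K'$, the sum over $k$ is negligible unless $j=j'=0$. The only monomial of this kind is $|pa_k|^2|p'a_k'|^2$, and its coefficient is $4\cdot\kappa/64$. The Taylor remainder $f$ satisfies $|\nabla^2f(v)|=o(|v|^2)$. By \eqref{eq:rem},
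$$\Big[D-\frac\kappa{16}|p|^2|p'|^2\sum_kb_k^2b_k'^2\Big]\le o(L^{-1})\,|p||p'|(1+|p|+|p'|)^2e^{-cL|s-s'|}.$$
Moreover, $[e^D-1-D]\le C[D]^2$ with $[D]=O(H^4/L)$, and $[e^{\Phi+\Phi'+(|p|^2+|p'|^2)/4}-1]=o(1)$. Integration shows that $\CC$ equals $\kappa c_1(\delta)c_1(\delta')\sum b_k^2b_k'^2$ within the stated error. The same applies to $\CC^\gamma$, with $\kappa=0$.
\end{proof}

\subsection{Summation over cells}
For $m\ge1$ put
$$J_m=\big\la T'\otimes T',\,q(z,z')^m+|\tau|^{2m}q(z,\bar z')^m\big\ra+\kappa\,\mathbf 1_{m=1}\sum_k\la T',b_k^2\ra^2 .$$

\begin{proposition}\label{prop:cov}
Uniformly in $\delta,\delta'\in[\delta_0,1]$,
$$\Cov(\la T',U_\delta\ra,\la T',U_{\delta'}\ra)=\sum_{m\ge1}c_m(\delta)c_m(\delta')J_m+o(B).$$
For fixed $\delta,\delta'$, this holds for arbitrary real distributions $T_Q$ satisfying \eqref{eq:C1}.
\end{proposition}
\begin{proof}
The covariance is the sum of $\la T_Q\otimes T_{Q'},\CC\ra$ over pairs of good cells. Call a pair resonant if $2Q\times2Q'$ contains a resonant pair of points. There are $O(BW^2)$ such pairs.

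For a resonant pair, use Lemma~\ref{lem:cell} in both models to increase $\delta$ and $\delta'$ to $\delta_1$ if they are smaller. This step is not needed for fixed $\delta,\delta'$. Proposition~\ref{prop:two}(ii) then gives $\la T_Q\otimes T_{Q'},\CC-\CC^\gamma\ra=O(L^{-1/1600})$. Also, $[\sum b_k^2b_k'^2]=O(1/L)$. Since $W^2L^{-1/1600}\to0$, on the resonant pairs we may replace $\CC$ by $\CC^\gamma+\kappa c_1(\delta)c_1(\delta')\sum b_k^2b_k'^2$ at a total cost of $o(B)$.

Proposition~\ref{prop:two}(iii) allows the same replacement on the other pairs, because the sum of $L^{-1}e^{-cL|s-s'|}$ over $Q'$ is bounded. It remains to apply Proposition~\ref{prop:two}(i).
\end{proof}

\subsection{The limits}\label{sub:limits}
Put $d=L|z-z'|$. The function $q$ attains its maximum $1$ on the diagonal. By Lemma~\ref{lem:weights}(ii) and (iii), $q\le e^{-c\min(d^2,1)}$ and $|\partial q|+|\partial'q|\le Cd$, and $q$ and its derivatives are $O((1+d)^{-3})$. Hence
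$$[q^m]\le Cme^{-cmd^2}\quad(d\le1),\qquad[q^m]\le Cd^{-3}\quad(d\ge1).$$
We integrate over $\Gamma\times\Gamma$ and $\Gamma\times\Gamma^*$ in case (a), and over $K\times K$ in case (b). Together with $|\la T',b_k^2\ra|\le Cw_k$ and \eqref{eq:w}, this gives
\begin{equation}\label{eq:Jm}
|J_m|\le CB\sqrt m .
\end{equation}
For fixed $m$ the same bounds justify dominated convergence below. They also let us replace $T'$ by $T$, since $T''$ involves $o(B)$ cells.

\emph{Case (a).} Near almost every point, $\Gamma$ dilated by $L$ converges to a line. On a line, the mixed normal derivative of $e^{-a|z-z'|^2}$ is $2ae^{-a|z-z'|^2}$, and its integral in $z'$ is $2\sqrt{\pi a}$. Here $a=m\pi n\rho$. At almost every point of $\Gamma\cap\Gamma^*$ the two curves have the same tangent, and points of $\Gamma\setminus\Gamma^*$ contribute nothing to the reflected term in the limit. So the first term of $J_m/L$ tends to $\frac{\sqrt m}{2\pi}(P+|\tau|^{2m}P^*)$.

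Let $\beta$ be the image under $z\mapsto|z|$ of the signed measure $d\theta/2\pi$ on $\Gamma$. Its atoms are the $\beta_r$. As $b_k$ is radial, $\la T,b_k^2\ra=\int\frac d{ds}b_k^2\,d\beta$, and $\frac d{ds}b_k^2=2(Lx_k+O(1))b_k^2$. By Lemma~\ref{lem:weights}(i), the kernel
$$\frac1L\sum_k\frac{db_k^2}{ds}(r)\,\frac{db_k^2}{ds}(r')$$
is bounded and tends to $0$ for $r\ne r'$. For $r=r'$ it tends to $\frac{4u''}\pi\int x^2e^{-2u''x^2}dx=r\sqrt{\rho(r)}$. Therefore
\begin{equation}\label{eq:lima}
\frac1B\sum_k\la T',b_k^2\ra^2\to\frac{P^\circ}{2\pi},\qquad\frac{J_m}B\to\frac{\sqrt m}{2\pi}\big(P+|\tau|^{2m}P^*+\kappa\mathbf 1_{m=1}P^\circ\big).
\end{equation}

\emph{Case (b).} We have $\int e^{-m\pi n\rho|y|^2}\lambda(dy)=1/(mn\rho)$. So the first term of $J_m/B$ tends to
$$\frac1{4\pi^2m}\int\big(\Delta h(z)^2+|\tau|^{2m}\Delta h(z)\Delta h(\bar z)\big)\frac{d\lambda}\rho .$$
By Lemma~\ref{lem:weights}(i), the measure $nb_k^2\,d\mu$ approximates the uniform probability measure on the circle $t(z)=k/n$. Hence $\la T,b_k^2\ra$ is the value of $(\Delta h)_{\rm rad}/(2\pi\rho)$ on this circle, up to $o(1)$. Summing over $k$ gives
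\begin{equation}\label{eq:limb}
\frac1B\sum_k\la T',b_k^2\ra^2\to\frac1{4\pi^2}\int(\Delta h)_{\rm rad}^2\frac{d\lambda}\rho .
\end{equation}

Now $c_m(\delta_0)^2\to\frac1{4m^2}$, and by \eqref{eq:Jm} we may sum the limits over $m$. Proposition~\ref{prop:cov} and Lemma~\ref{lem:reduce} give $\Var Z_n/B\to V(\Omega)$ in case (a), and $\Var Z_n/B\to V(h)$ in case (b). By bilinearity they also give, for fixed $\delta$,
\begin{equation}\label{eq:fixed}
\limsup_{n\to\infty}\frac{\Var(Z_n-\la T',U_\delta\ra)}B\le C\sum_{m\ge1}\sqrt m\Big(c_m(\delta)-\frac1{2m}\Big)^2 .
\end{equation}
The right-hand side tends to $0$ as $\delta\to0$.

\subsection{The mean in case (a)}
Let $z\in K'$ and $|p|\le H$. Up to a negligible multiple of $|p|^2$, the function $\Phi+|p|^2/4$ is a purely imaginary term $O(L^{-1/2}|p|^3)$ plus $O(L^{-1}|p|^4)$. The same holds for $\partial\Phi$. Hence
$$[\Re e^\Phi-e^{-|p|^2/4}]\le CL^{-1}|p|^2(1+|p|)^4e^{-|p|^2/4}.$$
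Larger $p$ are covered by Lemma~\ref{lem:char} and the decay of $\hat\vartheta$. By \eqref{eq:fourier}, $\E U_{\delta_0}$ equals a bounded constant plus an error which is $O(1/L)$ together with its derivatives $\partial$. Since $\la T',1\ra=-\la T'',1\ra=O(W)$, we get $\E\la T',U_{\delta_0}\ra=O(W)$. By Lemma~\ref{lem:weights}(iv) and Stokes' formula,
$$\la T,\log S\ra=\frac n{2\pi}\int_\Gamma t(z)\,d\theta+O(1)=n\mu(\Omega)+O(1).$$
Lemma~\ref{lem:reduce} yields $\E Z_n=n\mu(\Omega)+O(W\log n)$. This is the required estimate, as $\eta$ is arbitrarily small.

\section{Asymptotic normality}\label{sec:clt}
\subsection{Smooth functionals}
We use Chatterjee's second order Poincar\'e inequality \cite[Theorem 2.2]{Ch}. Let $Y$ be a $C^2$ function of finitely many independent real standard Gaussians, with finite fourth moment and variance $\sigma^2>0$. Then
\begin{equation}\label{eq:chat}
d_{TV}(Y-\E Y,N(0,\sigma^2))\le2\sqrt5\,\sigma^{-2}(\E|\nabla Y|^4)^{1/4}(\E\|\nabla^2Y\|_{\rm op}^4)^{1/4}.
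\end{equation}

\begin{proposition}\label{prop:clt}
Let $g:\C\to\R$ be even, with bounded derivatives of orders $1$, $2$ and $3$. Let $\phi=\phi_n$ be uniformly bounded real functions supported in $\bigcup_Q2Q$. Put
$$Y=B^{-1/2}\,n\int g(X)\phi\,d\lambda .$$
Then the bounded Lipschitz distance between $Y-\E Y$ and $N(0,\Var Y)$ tends to $0$.
\end{proposition}
\begin{proof}
The terms of $X$ with $k>Cn$ are negligible, and we drop them. Note that $n\int|\phi|\,d\lambda\le CB$ and $n\int b_k^2|\phi|\,d\lambda\le Cw_k$. Let $\gamma_k$ be independent real standard Gaussians.

\emph{Step 1.} Suppose that $\xi_k^\circ=v(\gamma_k)$, where $v$ is smooth, $v$, $v'$ and $v''$ are bounded, and $\E v(\gamma_0)=0$. The variance need not be $1$. Let $\nabla_kY$ be the gradient of $Y$ in the variable $\xi_k^\circ\in\R^2$. By \eqref{eq:bessel} and the Cauchy--Schwarz inequality, as a function of $(\xi_k^\circ)$, $Y$ has gradient of norm $O(1)$ and Hessian of operator norm $O(B^{-1/2})$. In the same way, $\nabla_kY$ is Lipschitz with constant $C(w_k/B)^{1/2}$. Gaussian concentration and \eqref{eq:w} give
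$$\sum_k\E|\nabla_kY-\E\nabla_kY|^4\le CB^{-2}\sum_kw_k^2\to0 .$$
Also, $|\E\nabla_kY|\le C\sup_{z\in K}|\E\nabla g(X(z))|$. This tends to $0$ by Lindeberg's theorem, since $\nabla g$ is odd, bounded and continuous. So $\max_k|\nabla_kY|\to0$ in $L^4$.

As a function of $(\gamma_k)$, $Y$ has bounded gradient, and its Hessian has norm at most $CB^{-1/2}+C\max_k|\nabla_kY|$. The claim follows from \eqref{eq:chat} along subsequences on which $\Var Y$ is bounded below. It is trivial along those on which $\Var Y\to0$.

\emph{Step 2.} In general we may write $\xi_k^\circ=v_0(\gamma_k)$ with a Borel function $v_0$. Given $\eps\in(0,1)$, choose $v$ as in Step 1 with $\|v(\gamma_0)-v_0(\gamma_0)\|_4\le\eps$, and let $\tilde Y$ be the corresponding statistic. It suffices to show that $F=(\tilde Y-Y)/\eps$ satisfies $\limsup_n\Var F\le C$, with $C$ independent of $\eps$.

The vectors $\omega_k=(\xi_k^\circ,(v(\gamma_k)-\xi_k^\circ)/\eps)$ are i.i.d.\ and centered, with $\E|\omega_k|^4\le C$. Put $\Xi=\sum\omega_ka_k$ and $\Psi(x,y)=(g(x+\eps y)-g(x))/\eps$. Then
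$$F=B^{-1/2}n\int\Psi(\Xi)\phi\,d\lambda,\qquad|\nabla\Psi|+|\nabla^2\Psi|\le C\min(1+|y|,1/\eps).$$
From now on $\nabla_k$ is the gradient in $\omega_k$, and a superscript $(k)$ means that $\omega_k$ is replaced by $0$. On the segment from $0$ to $\omega_k$, the Hessian of $F$ in this variable is bounded by
$$H_k=CB^{-1/2}n\int b_k^2\big(1+|\Xi^{(k)}|+\min(L^{-1/2}|\omega_k|,1/\eps)\big)|\phi|\,d\lambda .$$
Since $\Xi^{(k)}$ is independent of $\omega_k$, Minkowski's inequality and dominated convergence give $\E[(1+|\omega_k|^4)H_k^2]\le Cw_k^2/B$ for $n\ge n_0(\eps)$. By Taylor's formula,
$$|F-F^{(k)}|\le|\omega_k||(\nabla_kF)^{(k)}|+|\omega_k|^2H_k,\qquad|(\nabla_kF)^{(k)}|\le|\nabla_kF|+|\omega_k|H_k .$$
Here $(\nabla_kF)^{(k)}$ is independent of $\omega_k$. The Efron--Stein inequality therefore gives
$$\Var F\le\sum_k\E|F-F^{(k)}|^2\le C\sum_k\E|\nabla_kF|^2+\frac CB\sum_kw_k^2 .$$
The last term is bounded, by \eqref{eq:w}. By the dual of \eqref{eq:bessel}, the other is at most $CB^{-1}n\int\E|\nabla\Psi(\Xi)|^2\phi^2d\lambda\le C$.
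\end{proof}

\subsection{End of the proof of Theorems~\ref{th:count} and~\ref{th:smooth}}
Fix $\delta,\eps\in(0,1)$ and put $T^\eps=T'*\vartheta_{\eps/L}$. By \eqref{eq:C1}, $T^\eps$ has a density $n\phi$ with $|\phi|\le C_\eps$. So Proposition~\ref{prop:clt} applies to $B^{-1/2}\la T^\eps,U_\delta\ra$.

The distributions $T_Q-T_Q*\vartheta_{\eps/L}$ satisfy \eqref{eq:C1}. Their value on $\varphi$ is also at most $C\eps\max_{j\le2}\sup_{3Q}|\partial^j\varphi|$. Hence the numbers $J_m$ associated with $T'-T^\eps$ are $O(\eps^2m^4B)$. Since $c_m(\delta)$ decays rapidly, Proposition~\ref{prop:cov} gives
$$\limsup_{n\to\infty}B^{-1}\Var\la T'-T^\eps,U_\delta\ra\le C_\delta\eps^2 .$$
In view of \eqref{eq:fixed}, we can make $\limsup_nB^{-1}\Var(Z_n-\la T^\eps,U_\delta\ra)$ arbitrarily small by choosing first $\delta$ and then $\eps$. It follows that $B^{-1/2}(Z_n-\E Z_n)$ converges to the centered normal law with the variance found in Section~\ref{sub:limits}. Together with the estimate of the mean, this proves both theorems. \qed

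\section{Proofs of the remaining results}\label{sec:rest}
\subsection{Proof of Theorem~\ref{th:meso}}
Take $Z_n=\hat\mu_n(\Omega)$ and $B=r_n$, or $Z_n=r_n^2\int h\,d\hat\mu_n$ and $B=r_n^2$. The corresponding distribution $T$ involves $O(B)$ cells and satisfies \eqref{eq:C1}. All cells are good, so the remainder in Lemma~\ref{lem:reduce} is $o(1)$ in $L^2$. The proofs of Lemma~\ref{lem:cell}, Proposition~\ref{prop:cov}, \eqref{eq:Jm} and the results of Section~\ref{sec:clt} apply unchanged.

It remains to compute $J_m$. The reflected term is negligible. A centered annulus of width $1/L$ now meets only $O(r_n)$ cells. So $\sum w_k^2\le CBr_n/L=o(B)$, and the term with $\kappa$ disappears. In the rescaled variables $q$ is approximated by $e^{-r_n^2|z-z'|^2}$. The remaining term is therefore computed as in Section~\ref{sub:limits}, with $r_n^2$ in place of $n$ and $\rho=1/\pi$. This gives \eqref{eq:gauss}. \qed

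\subsection{Proof of Theorem~\ref{th:converse}}
Let $y$ be a bounded real function such that $y_k=y(\xi_k^\circ)$ satisfies $\E y_0=0$, $\E y_0\xi_0^\circ=0$ and $\E y_0^2=1$. Put $M=\E y_0|\xi_0^\circ|^2$. Since $|\xi_0^\circ|^2\notin L^2$, the linear functional $y\mapsto M$ is unbounded in the $L^2$ norm. It remains unbounded on a closed subspace of finite codimension. So we can make $M$ arbitrarily large.

The $y_k$ are centered and orthonormal. Hence
$$\Var\la T',U_{\delta_0}\ra\ge\sum_k\la T',\E y_kU_{\delta_0}\ra^2 .$$
Put $\psi_y(v)=\E y_0e^{i\Re(v\xi_0^\circ)}$. By \eqref{eq:fourier},
$$\E y_kU_{\delta_0}=-\int\psi_y(pa_k)\prod_{j\ne k}\psi(pa_j)\,\sigma_{\delta_0}(dp).$$
The function $\psi_y$ has bounded continuous second derivatives. Its Taylor polynomial of degree two is $-\frac14(M|v|^2+\Re M'v^2)$ for some $M'\in\C$. As $\ell\in C^2$, on $K'$ the product tends to $e^{-|p|^2/4}$ and its derivatives $\partial$ tend to $0$, uniformly in $z$ and $k$ and locally uniformly in $p$. Lemma~\ref{lem:char} and the decay of $\hat\vartheta$ justify passing to the limit under the integral. The term with $M'$ has mean zero over $\arg p$. Thus
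$$\E y_kU_{\delta_0}=\tfrac12Mb_k^2+o(L^{-1})e^{-|x_k|},$$
and this may be differentiated once. So $\la T',\E y_kU_{\delta_0}\ra=\frac12M\la T',b_k^2\ra+o(w_k)$. By Lemma~\ref{lem:reduce} and \eqref{eq:w},
$$\liminf_{n\to\infty}\frac{\Var Z_n}B\ge\frac{M^2}4\lim_{n\to\infty}\frac1B\sum_k\la T',b_k^2\ra^2 .$$
The last limit is positive by \eqref{eq:lima} or \eqref{eq:limb}, and $M$ is arbitrarily large. \qed

\subsection{Proof of Theorem~\ref{th:stable}}
The convergence is analogous to the stable limit theorem for trigonometric polynomials in \cite{IKM}. Choose $\varsigma_n$ with $L_0\P[|\xi_0|>\varsigma_n]\to1$. Put $y_k=(k-nt(z_0))/L_0$ and $\eta_k=e^{ik\arg z_0}\xi_k/\varsigma_n$. Up to a factor without zeros, $\GG_n(z_0e^{w/L_0})$ equals
$$\sum_k\eta_k\,e_k\,e^{y_kw}.$$
By Lemma~\ref{lem:weights}(i), the weights satisfy $e_k=e^{-y_k^2/2}+o(1)$ and $0\le e_k\le C_Ae^{-A|y_k|}$ for every $A$.

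Averages over long orbits of an irrational rotation converge uniformly. So the intensity measure of the independent points $(y_k,\eta_k)$ converges vaguely on $\R\times(\C\setminus\{0\})$ to $dy\otimes\frac\alpha{2\pi}|v|^{-\alpha-2}\lambda(dv)$. These points therefore converge to the Poisson process of jumps of a multiple of $\mathcal Z_\alpha$.

Let $w$ range over a compact set. The terms with $|\eta_k|\le\eps$ have total variance $O(\eps^{2-\alpha})$ by Karamata's theorem, and their total mean is negligible by Lemma~\ref{lem:weights}(ii). Cauchy's formula gives the same bound for the mean square of the supremum of their sum. For $0<p<\min(\alpha,1)$, the $p$th moment of the supremum of the sum of the terms with $|\eta_k|>\eps$ and $|y_k|>M$ is at most $C_\eps e^{-M}$, again by Karamata's theorem. Let $n\to\infty$, then $M\to\infty$, then $\eps\to0$. The series converges in distribution, locally uniformly, to a multiple of $F_\alpha$. As $F_\alpha(0)\ne0$ a.s., Hurwitz's theorem gives the convergence of the zeros.

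Now let $0<\alpha\le2$. The variable $e^{-(\Re w)^2/2}F_\alpha(w)$ has the same isotropic stable law for every $w$. So $\E|F_\alpha(w)|^p\le Ce^{p|w|^2/2}$ for $0<p<\alpha$. By the subharmonicity of $|F_\alpha|^p$ and the Borel--Cantelli lemma, $F_\alpha$ has order at most $2$ a.s. By Hadamard's theorem, its zeros determine it up to the exponential of a quadratic polynomial. In particular they determine, for every $M>0$, the third difference
$$\log|F_\alpha(0)|-3\log|F_\alpha(M)|+3\log|F_\alpha(2M)|-\log|F_\alpha(3M)| .$$
This expression does not change if each $F_\alpha(jM)$ is replaced by
$$e^{-(jM)^2/2}F_\alpha(jM)=\int e^{-(y-jM)^2/2}d\mathcal Z_\alpha(y).$$
As $M\to\infty$, these four integrals converge in law to independent copies of $F_\alpha(0)$. The limit law of the third difference thus has variance $20\Var\log|F_\alpha(0)|$.

Up to scale, $F_\alpha(0)$ is a standard complex Gaussian times the square root of an independent positive $(\alpha/2)$-stable variable, which is constant if $\alpha=2$. Hence, for small real $x$ and some $c>0$,
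$$\E|F_\alpha(0)|^{2x}=c^x\,\frac{\Gamma(1+x)\Gamma(1-2x/\alpha)}{\Gamma(1-x)}.$$
Differentiating the logarithm twice at $0$ gives $\Var\log|F_\alpha(0)|=\pi^2/(6\alpha^2)$. So the law of $\mu_{F_\alpha}$ determines $\alpha$. \qed

\end{document}
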